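# The narrow escape time in an arbitrary piecewise analytic geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Brownian particle is reflected in a domain $\Omega_\varepsilon\subset\mathbb R^n$ and absorbed on a set $A_\varepsilon$. We prove that in every subanalytic narrow escape problem, whatever its corners, cusps, necks or slits, the mean escape time is asymptotic to a constant times a product of rational powers of $\varepsilon$, $\log\frac1\varepsilon$, $\log\log\frac1\varepsilon,\dots$. We determine the law at arbitrary singular points of a subanalytic surface in $\mathbb R^3$, a problem postponed by Singer, Schuss, Holcman and Eisenberg. Fractional powers of the logarithm and iterated logarithms both occur in $\mathbb R^3$.

## 1. Introduction

Take the diffusion coefficient to be $1$. For a bounded open set $\Omega$ and a compact set $A$, let $H^1_A$ be the closure in $H^1(\Omega)$ of the functions vanishing near $A$. The mean escape time $T$ is the increasing limit, as $\mu\downarrow0$, of the solutions $T^\mu\in H^1_A$ of
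$$\int_\Omega(\nabla T^\mu\cdot\nabla\varphi+\mu T^\mu\varphi)=\int_\Omega\varphi\qquad(\varphi\in H^1_A).\tag{1.1}$$
So $\Delta T=-1$, with absorption on $A$ and reflection on the rest of $\partial\Omega$.

### Known results

Singer, Schuss, Holcman and Eisenberg [1] derived Rayleigh's law $T\sim|\Omega|/4\varepsilon$ for a circular window in a smooth wall, and its analogue for ellipses. They noted that singular boundary points change the law, and that in three dimensions the singularities are "much richer than in the plane". They postponed that problem. Planar corners and cusps are treated in [2].

Later work has proceeded one class of geometries at a time.

- For smooth walls, the curvature correction was found in [3] and made rigorous in [4, 5]. Small windows of general shape are treated through capacities in [6].
- Funnels were analysed formally in [7]. Many specific singular perturbations are treated in [10].
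- The most recent rigorous results cover spherical holes in smooth domains of any dimension [8], and slits and tubes in $\mathbb R^3$ [9].

For general algebraic geometry, Gromov [11] bounded the number of small eigenvalues. Mosca [12] studies capacity near particular subanalytic singularities, such as horns. Volumes in subanalytic families are known to have power-logarithmic asymptotics [13]. To my knowledge no such theorem was known for capacities or escape times, even up to bounded factors.

### New results

*Subanalytic* means globally subanalytic, that is, definable in $\mathbb R_{\rm an}$. This includes every set described by finitely many inequalities between polynomials, or between functions analytic on a closed box. A family is subanalytic if its total space is. *Definable* means definable in $\mathbb R_{\rm an,exp}$. A *log-monomial* is a finite product
$$\mathfrak m(\varepsilon)=\varepsilon^{r_0}\left(\log\tfrac1\varepsilon\right)^{r_1}\left(\log\log\tfrac1\varepsilon\right)^{r_2}\cdots,\qquad r_j\in\mathbb Q .$$

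**Theorem 1.** Let $(\Omega_\varepsilon,A_\varepsilon)$ be a subanalytic family of bounded domains and compact sets in $\mathbb R^n$. Suppose there is a domain $\Omega_0$ such that $|\Omega_\varepsilon|\to|\Omega_0|<\infty$ and each compact subset of $\Omega_0$ lies in $\Omega_\varepsilon\setminus A_\varepsilon$ for small $\varepsilon$. Suppose that at some point of $\Omega_0$ the time $T_\varepsilon$ is finite and tends to infinity. Then there are $c>0$ and a log-monomial $\mathfrak m$ such that
$$T_\varepsilon(x)\sim c\,\mathfrak m(\varepsilon)\qquad\text{locally uniformly in }x\in\Omega_0 .$$

This follows from a theorem on the conductance between disjoint compact sets $A$ and $B$,
$$C(\Omega;A,B)=\inf\Big\{\int_\Omega|\nabla u|^2:\ u\in H^1(\Omega),\ u=0\text{ near }A,\ u=1\text{ near }B\Big\}.$$

Write $f\asymp g$ if $f/g$ lies between two positive constants. Let $\mathcal E$ be the set of expressions built from positive variables and constants by products, rational powers, $\max$, and $\operatorname{lg}z=\log(2+z)$. Let $\mathcal M$ be the class of functions that, on each piece of a finite subanalytic partition, are $\equiv0$, $\equiv\infty$, or $\asymp F(f_1,\dots,f_m)$ with $F\in\mathcal E$ and $f_j>0$ subanalytic.

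**Theorem 2.** Let $(\Omega_\tau,A_\tau,B_\tau)$ be a subanalytic family with any number of parameters, with $\Omega_\tau\subset\mathbb R^n$ bounded and open. Let $C(\tau)$ be its conductance.

(a) $C\in\mathcal M$.

(b) For each $\delta>0$ there is a definable $g$ with $(1-\delta)g\le C\le(1+\delta)g$ for all $\tau$.

(c) If $\tau=\varepsilon\downarrow0$, then either $C$ is eventually zero or $C\sim c\,\mathfrak m(\varepsilon)$, with $c>0$ and $\mathfrak m$ a log-monomial.

**Corollary 3 (singular points in $\mathbb R^3$).** Let $\Omega\subset\mathbb R^3$ be a bounded subanalytic domain, let $\partial\Omega$ have dimension $2$ at $p$, and let $A_\varepsilon=\partial\Omega\cap\overline B(p,\varepsilon)$. Call $p$ a *spike* if the tangent cone of $\mathbb R^3\setminus\Omega$ at $p$ has dimension $1$. Then, for some $c>0$,
$$T_\varepsilon\sim c\,\frac{\log(1/\varepsilon)}{\varepsilon}\ \text{ at a spike},\qquad T_\varepsilon\sim c\,\frac{\varepsilon^2}{|\Omega\cap B(p,\varepsilon)|}\ \text{ otherwise}.$$

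**Proposition 4.** Semialgebraic families in $\mathbb R^3$ realize $T_\varepsilon\sim c\,\varepsilon^{-1}(\log\frac1\varepsilon)^k$ for every rational $k\in(0,\frac12]$, and also $T_\varepsilon\sim c\,\varepsilon^{-1}\log\log\frac1\varepsilon$.

These results prove that the constant $c$ exists. They do not give a formula for it or a rate of convergence.

### Method

Away from finitely many points, the geometry is locally a cylinder up to bounded distortion. Induction on dimension then reduces the energy to that of a one-dimensional electrical ladder, which can be decoupled. Each step loses a constant factor. Exact asymptotics survive because the property we propagate, tameness of an orthogonal projection, is unaffected by such losses (Lemma 4.2).

## 2. Tools from tame geometry

In Sections 2–6, all objects depend on a parameter $\tau$, usually suppressed. Constants in $\lesssim$ and $\asymp$ are independent of all parameters. We freely split the parameter set into finitely many pieces and replace functions in $\mathcal M$ by comparable definable ones.

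Both structures are o-minimal [14], so cell decomposition, uniform piecewise monotonicity and definable choice are available. We use four further facts.

**(F1)** [15] Given finitely many subanalytic $f_j(\tau,y)$, $y\in\mathbb R$, there is a finite subanalytic partition into graphs over $\tau$ and cells $\{\alpha(\tau)<\pm(y-\theta(\tau))<\beta(\tau)\}$, with $0\le\alpha<\beta\le\infty$. On each cell, $f_j\equiv0$ or $|f_j|\asymp a_j(\tau)|y-\theta(\tau)|^{q_j}$, with $a_j$ subanalytic and $q_j\in\mathbb Q$.

**(F2)** [14] Definable functions are piecewise compositions of subanalytic functions, $\exp$ and $\log$. Adjoining one element to a model of the theory of $\mathbb R_{\rm an}$ extends its value group by at most one dimension over $\mathbb Q$.

**(F3)** [16] A subanalytic family of $C^1$ functions on open sets, with uniformly bounded gradients, is uniformly Lipschitz on each piece of a finite subanalytic partition.

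**(F4)** [17] Every subanalytic family of nowhere dense subsets of $\mathbb R^n$ is carried, by a subanalytic family of uniformly bi-Lipschitz homeomorphisms of $\mathbb R^n$, into the union of the graphs of uniformly Lipschitz subanalytic functions $\zeta_1\le\dots\le\zeta_m$ on $\mathbb R^{n-1}$.

**Lemma 2.1.** $\mathcal M$ is closed under sums, products, reciprocals, minima and subanalytic substitutions. It is also closed under supremum, infimum and integration over a variable.

*Proof.* Only the second sentence needs proof. Each $F\in\mathcal E$ is *doubling*: $\log F$ is Lipschitz in the logarithms of the variables. By (F1) we must treat $F(a,x)$ for $\alpha<x<\beta$. The case $\beta\le2\alpha$ is immediate. Splitting and inverting $x$ if necessary, assume $\alpha>0$. It suffices to show that
$$\sup_{[\alpha,\beta]}F\qquad\text{and}\qquad \mathcal I(F)=F(\alpha)+\int_\alpha^\beta F\,\frac{dx}x$$
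are comparable to $\mathcal E$-expressions in $(a,\alpha,\beta)$. When $\beta\equiv\infty$ they may also be identically infinite.

Let $d$ be the *depth* of $F$, the nesting depth of $\operatorname{lg}$ around $x$. A *segment* is a possibly degenerate interval with endpoints in $\mathcal E\cup\{\infty\}$ and a marked finite end $\theta$. On it put $X=\max(x/\theta,\theta/x)$ and $y=1+\log X$. We claim that $[\alpha,\beta]$ can be cut into a fixed number of segments on each of which
$$F\asymp X^qS(y).\tag{2.1}$$
Here $q\in\mathbb Q$, and $S\in\mathcal E$ has depth less than $d$ in $y$, or is independent of $y$ if $d=0$.

Two remarks let us refine subdivisions. First, cut a subsegment at its geometric midpoint and mark the outer end $\theta'$ of each half, leaving an unbounded subsegment whole. On each part the old $y$ is comparable to $y(\theta')$ or to $y(\theta')+y'$, so (2.1) persists. Second, if the endpoints of a segment have bounded ratio, any formula (2.1) becomes true after multiplying $S$ by $F(\theta)/S(1)$. Hence cut points can be forced into a segment using $\max$ and $\min$, and subdivisions can be overlaid without knowing the order of their points.

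The claim therefore passes to products and powers. It remains to treat $\max(1,G)$ and $\operatorname{lg}G$ for $G=X^qS(y)$. This is clear if $q=0$. If $q>0$, doubling gives
$$(X'/X)^{q/2}\lesssim G(X')/G(X)\lesssim(X'/X)^{2q}\qquad(X'\ge X\ge1).\tag{2.2}$$
Put $y_0=\operatorname{lg}(1/S(1))$ and $X_*=\max(1,S(y_0)^{-1/q})$. If $S(1)\gtrsim1$, then $X_*\asymp1$ and $G\gtrsim1$. If $S(1)$ is small, then $\log S(y_0)=\log S(1)+O(\log y_0)$. In that case $1+\log X_*\asymp y_0$, so $G(X_*)\asymp1$. If $q<0$, apply this to $1/G$.

Cut at $X_*$. Except on segments of bounded ratio, $G\lesssim1$ on one fixed side and $G\gtrsim1$ on the other. On the first side both functions are $\asymp1$. On the second, $\max(1,G)\asymp G$ and $\operatorname{lg}G\asymp\operatorname{lg}G(\theta')+y'$, where $\theta'$ is the end at which $X^q$ is least. This proves the claim.

On a segment with $q\ne0$, (2.2) shows that the supremum and $\mathcal I$ are comparable to the largest endpoint value, or are infinite. If $q=0$, they become $\sup S$ and $\mathcal I(yS)$ in the variable $y$. These are explicit if $d=0$, and otherwise induction on $d$ applies. ∎

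The next two proofs use the compactness theorem of model theory. In an elementary extension of either structure, $\asymp$ and $\ll$ refer to real constants. The *value* of a nonzero element is the $\asymp$-class of its modulus.

Let $M\supset\mathbb R$ be definably closed and $y\notin M$. Elements definable over $M$ and $y$ have the form $s(y)$ with $s$ definable over $M$, so they can be differentiated. Write $s^\dagger=s'/s$. Call $s\neq0$ *new* if its value is not a value of $M$. Then
$$s\text{ new and }w\text{ bounded}\quad\Longrightarrow\quad w'\ll s^\dagger.\tag{2.3}$$
Otherwise, take $s>0$ as coordinate. The bounds $|w|\le K$ and $|s\,dw/ds|>1/K$, with $K$ real, hold on an $M$-definable interval around $s$. Since $s$ is new, this interval has infinite logarithmic length. That contradicts the mean value theorem.

**Lemma 2.2.** For definable $f(\tau,y)>0$ and $\delta>0$, there is a definable $G$ with $|\partial_yG-f|\le\delta f$ for all but boundedly many $y$. Consequently, for any definable $f(\tau,x)$, $x\in\mathbb R^m$, there is a definable $g$ such that
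$$\Big|g(\tau)-\int f\,dx\Big|\le\delta\int|f|\,dx\tag{2.4}$$
on the (definable) set where the right side is finite.

*Proof.* We adapt Rosenlicht's asymptotic integration in Hardy fields. By compactness it suffices, with $M$ the definable closure of $\tau$ and $y\notin M$, to find $G$ with $G'/f-1\ll1$.

Let $K$ be the subanalytic closure of $M$, $y$, and the finitely many exponentials and logarithms in an expression for $f$. By the chain rule $K$ is closed under differentiation. By (F2) its value group has finite dimension over that of $M$.

If $K$ has no new element, then $f\sim c\in M$ and $G=cy$ works. Otherwise, new elements with $s_1^\dagger\gg s_2^\dagger\gg\cdots$ have independent values over $M$. Indeed, the logarithmic derivative of a relation $\prod s_j^{n_j}=cw$, with $c\in M$ and $w\asymp1$, would contradict (2.3). So some new $s\in K$ has $|s^\dagger|$ least up to a real factor.

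Put $h=f/s^\dagger$. If $h\sim c\in M$, take $G=c\log|s|$. Otherwise $h$ is new, so $w=s^\dagger/h^\dagger$ is bounded. Then $G=hw$ satisfies $G'=f(1+w'/s^\dagger)$, and (2.3) applies.

To get (2.4), integrate $f_+$ and $f_-$ one variable at a time. ∎

The next lemma, and the lifting step in Proposition 3.1, follow Valette's Lipschitz triangulation technique [17].

**Lemma 2.3.** A subanalytic $f\ge0$ on $\mathbb R^n$ is piecewise either zero or $\asymp a(\tau)\prod_j\operatorname{dist}(x,W_j)^{q_j}$, with $a$ and $W_j$ subanalytic and $q_j\in\mathbb Q$.

*Proof.* Work at a point $(\tau,x)$ of an elementary extension of $\mathbb R_{\rm an}$, and let $M$ be generated by $\tau$. Let $\Delta$ be the $\mathbb Q$-span of the values of $M$ and of the nonzero distances from $x$ to $M$-definable sets. By compactness it suffices to show that every nonzero $f(x)$ has value in $\Delta$.

By induction on $n$, this holds on the model $K_i$ generated by $M$ and the $x_j$ with $j\neq i$. Suppose it fails for $f$. By (F1), for each $i$ there is $\theta_i\in K_i$ such that $s_i=x_i-\theta_i$ has value outside $\Delta$. So $s_i$ is new over $K_i$.

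By (F1) again, every nonzero $g(x)$ equals $a|s_i|^qw$ with $a\in K_i$ and $w\asymp1$. Then (2.3) gives $|\partial_ig/g|\lesssim1/|s_i|$. Choose $i$ with $|s_i|$ least. For $j\ne i$,
$$|\partial_j\theta_i|=|\partial_js_i|\lesssim|s_i|/|s_j|\le1 .$$
By (F3) and McShane extension, $\theta_i$ can be taken globally Lipschitz. Then $|s_i|$ is comparable to the distance from $x$ to its graph, a contradiction. ∎

**Lemma 2.4.** A bounded subanalytic subset of $\mathbb R_t\times\mathbb R^{n-1}$ has a finite subanalytic partition such that, for each piece, the volume of the $t$-slice is comparable to a unimodal function of $t$.

*Proof.* Let $\mathcal K$ consist of the positive functions $F(z_1,\dots,z_m)$ whose logarithm is concave and Lipschitz in the $\log z_j$. Integrate out the last $n-1$ variables in turn, partitioning by (F1). We claim the integrand stays comparable to an element of $\mathcal K$ evaluated at subanalytic functions.

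Each step has the form $\int_\alpha^\beta F(ax^q)\,dx$, where $ax^q=(a_jx^{q_j})_j$. If $\beta\le2\alpha$, it is $\asymp(\beta-\alpha)F(a\beta^q)$. If $\alpha=0$, it is $\beta\int_0^1F(a\beta^qs^q)\,ds$. Otherwise it is
$$\asymp\int_0^\infty F(ax^q)\min(1,x/\alpha,\beta/x)^K\,dx$$
for large $K$. All three lie in $\mathcal K$ by Prékopa's theorem.

A last application of (F1) makes the volume comparable to a log-concave function of $\log|t-\theta|$ on an interval on one side of $\theta$. Such a function is unimodal. ∎

## 3. Geometry

**Proposition 3.1 (cylindrical charts).** Given finitely many subanalytic $f_l\ge0$ on $\mathbb R^n$, there are a subanalytic family of finite nonempty sets $P$ and a constant $c>0$ with the following property. Put $\rho=\operatorname{dist}(\cdot,P)$. There is a subanalytic family of uniformly bi-Lipschitz embeddings
$$\Phi_q:(-c\rho(q),c\rho(q))^n\to\mathbb R^n,\qquad\Phi_q(0)=q\notin P,$$
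such that $f_l(\Phi_q(t,y))\asymp f_l(\Phi_q(0,y))$, where $t$ is the first coordinate.

We may enlarge $P$ and decrease $c$. By invariance of domain, the image of $\Phi_q$ contains a ball about $q$ of radius $\asymp\rho(q)$.

*Proof.* Suppose $\Phi_q^{-1}(W)$ is independent of $t$. Then $\operatorname{dist}(\Phi_q(t,y),W)\asymp\operatorname{dist}(\Phi_q(0,y),W)$ on a smaller cube. Indeed, distances small compared with $\rho(q)$ can be measured in the chart, and larger ones change by a bounded factor. By Lemma 2.3 it therefore suffices to treat indicator functions.

If $n=1$, let $P$ contain all boundary points of the sets and use translations.

Let $n\ge2$. After the change of coordinates in (F4), all boundaries lie in the graphs of $\zeta_1\le\dots\le\zeta_m$. Over each $x'\in\mathbb R^{n-1}$, each set is a union of some of the points $\zeta_i(x')$ and some of the complementary intervals. Which ones occur is recorded by finitely many subanalytic subsets of $\mathbb R^{n-1}$. Apply the induction hypothesis to their indicators and to the gaps $\zeta_{i+1}-\zeta_i$. This gives $P'$ and charts $\Phi'$.

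Let $Z(t,y,\cdot)$ be the piecewise affine homeomorphism of $\mathbb R$ that sends each $\zeta_i(\Phi'(0,y))$ to $\zeta_i(\Phi'(t,y))$ and has slope $1$ on the unbounded intervals. The gaps change by bounded factors, so $\partial_zZ\asymp1$. Also $Z$ is continuous with bounded partial derivatives, hence Lipschitz. Thus
$$(t,y,z)\mapsto\big(\Phi'(t,y),\,Z(t,y,q_n+z)\big)$$
is a chart with the required properties. Its size, however, is only $\asymp\operatorname{dist}(q,\Gamma)$, where $\Gamma=P'\times\mathbb R$.

Repeat the construction, adding $\Gamma$ to the set to which (F4) is applied. This gives a second exceptional set $\tilde\Gamma$. In the second coordinates, $\tilde\Gamma$ consists of vertical lines and $\Gamma$ lies in Lipschitz graphs. Let $P$ be the finite set where these lines meet these graphs. Then $\rho(q)\lesssim\operatorname{dist}(q,\Gamma)+\operatorname{dist}(q,\tilde\Gamma)$, so one of the two charts at $q$ is large enough. ∎

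**Proposition 3.2.** Let $\Omega\subset\mathbb R^n$ be bounded, open and subanalytic. Write $E(u)=\int_\Omega|\nabla u|^2$.

(a) $\Omega$ has a finite subanalytic partition whose pieces $D$ satisfy $\inf_c\int_D|u-c|^2\lesssim(\operatorname{diam}\Omega)^2E(u)$ for $u\in H^1(\Omega)$.

(b) Let $n\ge2$, and let $P$ be given by Proposition 3.1 for a list containing $1_\Omega$. There are $\lambda>1$ and a finite subanalytic partition $\Omega\setminus P=\bigsqcup D_i$ with the following property. Put $\Sigma_r=\{r/\lambda<\rho<\lambda r\}$. For each bounded $u\in H^1(\Omega)$ there are smooth functions $v_i$ on $(0,\infty)$ with
$$\int_0^\infty\!\!\int_{D_i\cap\Sigma_r}\Big(\frac{|u-v_i(r)|^2}{r^2}+v_i'(r)^2\Big)dx\,\frac{dr}r\lesssim E(u),\tag{3.1}$$
$$\int_{D_i}\Big(\frac{|u-v_i(\rho)|^2}{\rho^2}+v_i'(\rho)^2\Big)dx\lesssim E(u).\tag{3.2}$$

*Proof.* Part (a) is clear for $n=1$. Assume it in dimension $n-1$.

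*Proof of (b).* For each $r$, cover $\{r/2\le\rho\le2r\}$ by boundedly many charts lying in $\{r/3<\rho<3r\}$, chosen subanalytically. In a chart, $\Omega$ is a product $I\times\omega$. Apply (a) to $\omega$ and the Poincaré inequality to $I$. This covers $\Omega\cap\{r/2\le\rho\le2r\}$ by boundedly many subanalytic sets $G_{j,r}$ with
$$\inf_c\int_{G_{j,r}}|u-c|^2\lesssim r^2\int_{\Omega\cap\{r/3<\rho<3r\}}|\nabla u|^2 .$$

Let $j(x,r)$ be the least $j$ with $x\in G_{j,r}$. As $\sigma$ runs through $(1,1.1)$, the index $j(x,\sigma\rho(x))$ changes at most $N$ times, with $N$ uniform. Divide $(1,1.1)$ into $N+1$ intervals $(\sigma_l/\lambda^2,\sigma_l\lambda^2)$. The index is constant on one of them. Partition $\Omega\setminus P$ according to the first such $l$ and the constant value $j$. For each piece $D_i$ and every $r$,
$$D_i\cap\{r/\lambda^2<\rho<\lambda^2r\}\subset G_{j,\sigma_lr}.$$

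Let $c_i(r)$ be the mean of $u$ on the left-hand set, or zero if that set is null. The integral of $|u-c_i(r)|^2$ over that set is $\lesssim r^2\int_{\Omega\cap\{r/4<\rho<4r\}}|\nabla u|^2$. Let $v_i$ be a mollification of $c_i$ in the variable $\log r$, at scale $\log\lambda$. For all $x$ and $r$,
$$|u(x)-v_i(r)|^2+r^2v_i'(r)^2\lesssim\int_{r/\lambda}^{\lambda r}|u(x)-c_i(r')|^2\,\frac{dr'}{r'} .$$
Fubini's theorem gives (3.1) and (3.2).

*Proof of (a).* Add a point of $\Omega$ to $P$, so that $\rho\le\operatorname{diam}\Omega$ on $\Omega$. Split each $D_i$ according to the nearest $p\in P$ and the dominant coordinate of $x-p$, with its sign. Replacing that coordinate by $\rho$ is a change of variables with Jacobian $\asymp1$. By Lemma 2.4 we can split further, so that on each piece the density of $\rho$ is comparable to a unimodal function $\mu$.

If $t_0$ is the mode of $\mu$, then $\mu\ge\mu(t)$ between $t$ and $t_0$. Hence
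$$\mu(t)|v_i(t)-v_i(t_0)|^2\le\operatorname{diam}\Omega\int v_i'^2\mu .$$
Integrate in $t$ and use (3.2). Truncation removes the boundedness assumption on $u$. ∎

## 4. Tame quadratic forms

Our Hilbert spaces are of the form $L^2(\mathbb R^m;\mathbb R^d)$, possibly with definable weights.

A bounded family of vectors $w_\tau$ is *tame* if for each $\delta>0$ there is a definable family $Y_\tau$ with $\|w_\tau-Y_\tau\|\le\delta$ for all $\tau$. By (2.4), inner products of tame vectors are uniform limits of definable functions.

A bounded family of operators is *tame* if it and its adjoint preserve tameness of vectors, including vectors that depend on extra parameters. The following operators are tame:

- multiplication by bounded definable matrices, and isometries induced by definable changes of variables;
- the map $c\mapsto cw$, for a tame vector $w$;
- integral operators with a definable kernel $k$ such that $|k|$ defines a uniformly bounded operator, by (2.4);
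- sums, products, uniform norm limits and direct integrals of tame operators.

For direct integrals, regard the integration variable as a parameter and normalize each fibre using (2.4).

**Lemma 4.1.** Let $\psi$ be piecewise polynomial, supported in $[-1,1]$, with $\int\psi=0$. Put $\psi_h=h^{-1}\psi(\cdot/h)$. The wavelet transform $\mathcal W_\psi f(x,h)=\psi_h*f(x)$ is tame from $L^2(\mathbb R)$ to $L^2(dx\,dh/h)$.

*Proof.* It is bounded by Plancherel's theorem. A definable $f\in L^2$ splits into boundedly many monotone pieces of constant sign. After translation, reflection and a change of sign, each piece is nonnegative and nonincreasing on $(0,\infty)$ and vanishes on $(-\infty,0)$. For such $f$ write
$$\psi_h*f(x)=\int\psi_h(x-x')\big(f(x')-f(x)1_{x>2h}\big)\,dx'.$$
The integral of the absolute value is $\lesssim F_h(x)$, where
$$F_h(x)=1_{|x|\le2h}\,\frac1h\int_0^{3h}f+1_{x>2h}\,\big(f(x-h)-f(x+h)\big).$$
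The square of the second term has $x$-integral at most $\int_h^{3h}f^2$. With Hardy's inequality this gives $\iint F_h^2\,dx\,dh/h\lesssim\|f\|^2$. So (2.4) approximates $\mathcal W_\psi f$ to any relative accuracy.

Also $\|F_h\|_1\lesssim h^{1/2}\|f\|$ and $\|F_h\|_\infty\lesssim h^{-1/2}\|f\|$. For the adjoint, apply this to each slice $g_h$ of a definable $g(x,h)$. The resulting majorants satisfy $\int F_hF_{h'}\lesssim(h/h')^{1/2}\|g_h\|\|g_{h'}\|$ for $h\le h'$. Schur's test gives $\|\int F_h\,dh/h\|\lesssim\|g\|$, and (2.4) applies again. ∎

A *form* consists of a vector space of states, a linear map $J$ from states to $L^2$, and a surjective linear map assigning *terminal values* $\xi\in\mathbb R^N$ to each state. The energy of a state is $\|J\cdot\|^2$. We specify $J$ by writing the energy as a sum of squares.

Let $W^\xi$ be the closure of the image of the states with terminal values $\xi$. Let $w[\xi]$ be its element of least norm, and put $Q(\xi)=\|w[\xi]\|^2$. The form is *tame* if:

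1. the orthogonal projection $\mathsf P$ onto $W^0$ is tame;
2. for each fixed $\xi$ there is a definable $\nu\asymp\|w[\xi]\|$ such that $w[\xi]/\nu$ is tame, where $0/0=0$.

It is *good* if in addition $Q(\xi)\in\mathcal M$ for each fixed $\xi$.

We have $w[\xi]=(1-\mathsf P)w$ for every $w\in W^\xi$. So, given condition 1, condition 2 may be checked on any $w\in W^\xi$ with $\|w\|^2\lesssim Q(\xi)$.

The next lemma is a version of Nepomnyaschikh's fictitious space lemma from numerical analysis.

**Lemma 4.2 (transfer).** Let $\tilde J$ be a tame (or good) form, and let $J$ have the same terminals. Let $\Pi$ be a tame operator with $\Pi\tilde W^\xi\subset W^\xi$ for all $\xi$. Suppose each $w$ in a dense subset of $W^\xi$ has a preimage in $\tilde W^\xi$ of norm $\lesssim\|w\|$. Then $J$ is tame (or good).

*Proof.* Clearly $Q\asymp\tilde Q$. The operator $S=\Pi\tilde{\mathsf P}\Pi^*$ is tame and self-adjoint, with range in $W^0$. If $w=\Pi\tilde w\in W^0$ is as in the hypothesis, then
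$$\|w\|^2=\langle\tilde{\mathsf P}\Pi^*w,\tilde w\rangle\lesssim\langle Sw,w\rangle^{1/2}\|w\| .$$
So $S$ vanishes on $(W^0)^\perp$, and its spectrum on $W^0$ lies in a fixed compact subinterval of $(0,\infty)$. Hence $\mathsf P$ is a uniform limit of polynomials in $S$, and is tame. Condition 2 holds for $\Pi\tilde w[\xi]$. ∎

In our forms, constants have zero energy and taking absolute values does not increase energy. So they are *Markov*: $Q(\xi)=\sum q_{\alpha\beta}(\xi_\alpha-\xi_\beta)^2$ with $q_{\alpha\beta}\ge0$. Write $\xi=\text{const}+\sum t_k1_{S_k}$, with nested sets $S_k$ and $t_k>0$. Then
$$Q(\xi)\asymp\sum_kt_k^2Q(1_{S_k})\asymp\sum_{\alpha\ne\beta}c_{\alpha\beta}(\xi_\alpha-\xi_\beta)^2,\qquad c_{\alpha\beta}=\min_{\alpha\in S,\ \beta\notin S}Q(1_S).\tag{4.1}$$
For the second comparison, use $q_{\alpha\beta}\le c_{\alpha\beta}$ in one direction and the largest $t_k$ separating $\alpha$ from $\beta$ in the other. For Markov forms it therefore suffices to consider *cut vectors* $\xi=1_S$.

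**Lemma 4.3 (gluing).** A finite sum of tame (or good) forms, whose terminal values are fixed linear functions of a common vector, is tame (or good). Releasing a terminal of a Markov form, so that its value becomes free, preserves both properties.

*Proof.* For a sum, $W^\xi$ is a product. Releasing terminal $N$ replaces $W^0$ by $W^0\oplus\mathbb Rw[e_N]$, whose projection is tame. For a cut vector, the better of the choices $\xi_N=0$ and $\xi_N=1$ is optimal within a factor $2$. ∎

## 5. Ladders

In this section, states are locally absolutely continuous functions of finite energy.

**Lemma 5.1.** Let $I=[s_0,s_1]$ or $(s_0,s_1]$. Let $a,b\ge0$ be definable. For each parameter, assume $a$ is bounded and $b$ is integrable on compact subsets of $I$. Consider
$$\int_I\big(a\,w'^2+b\,(w-\xi_0)^2\big)\,dr,$$
whose terminals are $\xi_0$ and the values of $w$ at the ends belonging to $I$. This form is tame. If $a,b\in\mathcal M$ and $s_0,s_1$ are free parameters, it is good.

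*Proof.* Take $\xi_0=0$. Put
$$\kappa_0=\inf_{s_0<s<s_1}\Big[\Big(\int_{s_0}^s\frac{dr}a\Big)^{-1}+\int_{s_0}^sb\Big],$$
and define $\kappa_1$ symmetrically. On the closed interval,
$$Q(1,0)\asymp\kappa_0,\qquad Q(0,1)\asymp\kappa_1,\qquad Q(1,1)\asymp\min\Big(\int_Ib,\ \kappa_0+\kappa_1\Big).\tag{5.1}$$
On the half-open interval, $Q(1)\asymp\min(\int_Ib,\kappa_1)$.

For the lower bounds, start at an end where $w=1$ and stop when $w$ first equals $1/2$, if it does. For the upper bounds, use $w\equiv1$ or ramps with $|w'|$ proportional, up to bounded factors, to $1/(a+\eta)$, with $\eta$ small. When $Q>0$, Lemma 2.2 and definable choice make these near-minimizers definable. Lemma 2.1 gives the assertion about $\mathcal M$.

It remains to show that $\mathsf P$ is tame. By Lemma 4.3 we may subdivide $I$. If $a\equiv0$ in the interior, then $W^0=0\oplus L^2(\{b>0\})$ and we are done. Otherwise we may assume that in the interior $a$ is positive and continuous and $V=ab$ is monotone, and that $1/a$ is integrable at one end belonging to $I$.

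Lemma 2.2 gives a definable coordinate $t$ with $dt\asymp dr/a$. The energy becomes comparable to $\int(w_t^2+Vw^2)\,dt$. At an open end with finite $t$, the function $w$ has a limit. If $b$ is not integrable there, this limit is $0$. If $b$ is integrable there, treat the limit as a terminal and release it afterwards. So we may assume $w=0$ at every end with finite $t$.

Let $\ell(t)$ be the minimum of the distance to these ends and $\inf_s(V(s)^{-1/2}+|t-s|)$. It is definable, positive and $1$-Lipschitz, and $V\le\ell^{-2}$.

Given $s$, consider the interval of length $V(s)^{-1/2}$ adjacent to $s$ on the side where $V\ge V(s)$. Either it reaches an end where $w=0$, or the mean of $|w|$ on it is at most the integral of $\sqrt V|w|$ over it. It follows that $|w|/\ell$ is bounded by a constant times the Hardy–Littlewood maximal function of $|w_t|+\sqrt V|w|$. Therefore
$$\int(w_t^2+Vw^2)\,dt\asymp\int(w_t^2+\ell^{-2}w^2)\,dt .$$

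Choose a definable $z$ with $dz\asymp dt/\ell$. It ranges over $\mathbb R$. With $w=\sqrt\ell\,f$, the energy is comparable to $\int_{\mathbb R}(f_z^2+f^2)\,dz$, and $W^0$ corresponds to all of $H^1(\mathbb R)$. The projection for this last form is built from constants and convolutions with $e^{-|z|}$ and its derivative, so it is tame. Apply Lemma 4.2. ∎

A *ladder* on $(0,R]$ has finitely many *rails* $v_i(r)$ and at least one terminal. A terminal is regarded as a constant function $v_\alpha\equiv\xi_\alpha$. The energy is
$$\int_0^R\Big(\sum_{\text{rails}}a_iv_i'^2+\sum_{i<k}b_{ik}(v_i-v_k)^2\Big)dr .$$
We assume the $a_i\ge0$ are bounded. The *rungs* $b_{ik}\ge0$ are integrable on compact subsets of $(0,R]$, and on all of $(0,R]$ if $i$ or $k$ is a terminal.

**Proposition 5.2.** A ladder with $R$ subanalytic and definable weights in $\mathcal M$ is good.

*Proof.* Cut $(0,R]$ definably into boundedly many intervals, inside each of which the $a_i$ and the $b_{ik}$ have fixed orderings. Fix one interval.

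Run Kruskal's algorithm as follows. Start with singleton clusters and take the rungs in decreasing order. Merge the two clusters joined by a rung, unless they coincide or both contain a terminal. The *leader* of a cluster is its member with the largest $a_i$, counting terminals as $a=\infty$ and breaking ties in a fixed way. At each merger, *record* the cluster $H$ with the weaker leader, and set
$$w_H=v_{\text{leader of }H}-v_{\text{leader of the other cluster}} .$$
At the end, each index $i$ lies in a cluster $H_\alpha$ with exactly one terminal $\alpha$. Telescoping gives
$$v_i=\xi_\alpha+\sum_{\text{recorded }H\ni i}w_H .\tag{5.2}$$
This is an invertible linear change of variables. Call the output of the algorithm a *pattern*. For any pattern put
$$a_H=\sum_{i\in H}a_i,\qquad b_H=\sum_{i\in H,\,k\notin H}b_{ik},\qquad b^*_{\alpha\beta}=\sum_{i\in H_\alpha,\,k\in H_\beta}b_{ik}.$$
By (5.2), for *every* pattern,
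$$\sum a_iv_i'^2+\sum b_{ik}(v_i-v_k)^2\lesssim\sum_H\big(a_Hw_H'^2+b_Hw_H^2\big)+\sum_{\alpha<\beta}b^*_{\alpha\beta}(\xi_\alpha-\xi_\beta)^2.\tag{5.3}$$

For the pattern given by the true ordering, the reverse inequality also holds. We check each type of term.

- Each of the two leaders defining $w_H$ is constant or has $a_i\gtrsim a_H$. This controls $a_Hw_H'^2$.
- A recorded $H$ contains no terminal, so no rung leaving it is stronger than the merging rung. The two leaders are joined by a path of rungs at least that strong. This controls $b_Hw_H^2$.
- The last sum is then controlled by (5.2).

Make the rail values at the breakpoints into terminals. The right side of (5.3) is a sum of tame forms, by Lemma 5.1. The components on the left are obtained from those on the right by a bounded definable matrix. So each piece of the ladder is tame by Lemma 4.2, and the whole ladder is tame by Lemma 4.3.

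The breakpoints need not be subanalytic, so membership in $\mathcal M$ needs one more step. Fix a cut vector $\xi$. Choose a number of intervals within the bound above, a pattern for each interval, and values $0$ or $1$ for the rails at each breakpoint. There are finitely many such choices $o$.

Regard the breakpoints $s$ as free parameters, and let $G_o(\tau,s)$ be the infimum of the integrated right side of (5.3). Then $G_o\in\mathcal M$ by Lemmas 5.1 and 2.1. We always have $Q(\xi)\lesssim G_o(\tau,s)$. For each $\tau$ the reverse holds for some $(o,s)$, by the preceding argument and the proof of Lemma 4.3. Hence $Q(\xi)\asymp\min_o\inf_sG_o\in\mathcal M$. ∎

## 6. Proof of Theorem 2

**Proposition 6.1.** Let $\Omega\subset\mathbb R^n$ be bounded, open and subanalytic. Let $V_1,\dots,V_N\ge0$ be subanalytic and bounded for each parameter. Then the form
$$\int_\Omega\Big(|\nabla u|^2+\sum_\alpha V_\alpha(u-\xi_\alpha)^2\Big),\tag{6.1}$$
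on finite-energy functions $u\in H^1_{\rm loc}(\Omega)$, is good.

*Proof.* For $n=1$ it is a finite sum of ladders. Let $n\ge2$ and assume the result in dimension $n-1$.

**Step 1: infinite cylinders.** Let $\omega\subset\mathbb R^{n-1}$ and $V$ be as in the proposition, with $\inf V>0$. We show that
$$\int_{\mathbb R\times\omega}\big(|\nabla u|^2+V(y)u^2\big),$$
with no terminals, is tame.

The direct integral of the forms $\int_\omega(|\nabla_yU|^2+(V+h^{-2})U^2)$ with respect to $dt\,dh/h$ is tame by induction. Take an even $C^1$ function $\psi$ as in Lemma 4.1, normalized so that $\mathcal W_\psi^*\mathcal W_\psi=1$. Put $u=\mathcal W_\psi^*U$. Then
$$\nabla_yu=\mathcal W_\psi^*\nabla_yU,\qquad\sqrt Vu=\mathcal W_\psi^*(\sqrt VU),\qquad\partial_tu=-\mathcal W_{\psi'}^*(U/h).$$
These formulas define a tame $\Pi$.

Given $u$, take $U=\mathcal W_\psi u$. It has comparable energy by Plancherel's theorem, since $\int_0^\infty|\hat\psi(s)|^2s^{-3}ds<\infty$. Lemma 4.2 applies.

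**Step 2: charts.** Apply Proposition 3.1 to $1_\Omega$ and the $V_\alpha$, and take $D_i$ and $\Sigma_r$ from Proposition 3.2(b). For each $r$, choose subanalytically a bounded number of charts inside $\Sigma_r$, centred on a fine net of
$$\Sigma_r'=\{r/\sqrt\lambda\le\rho\le\sqrt\lambda\,r\}.$$
Choose subanalytic Lipschitz functions $0\le\chi_{j,r}\le1$ supported in the charts, with $|\nabla\chi_{j,r}|\lesssim1/r$ and $\sum_j\chi_{j,r}=1$ on $\Sigma_r'$.

Let $Z_{j,r}$ be the part of $\Omega$ in the $j$th chart. We claim that
$$E_{j,r}(u;\xi,\eta)=\int_{Z_{j,r}}\Big(|\nabla u|^2+\sum_\alpha V_\alpha(u-\xi_\alpha)^2+r^{-2}\sum_i1_{D_i}(u-\eta_i)^2\Big)$$
is good, with terminals $(\xi,\eta)$.

By Lemma 4.2 we may work on $I\times\omega$, with $|I|\asymp r$ and $V_\alpha=V_\alpha(y)$. The last weights become functions $U_i(t,y)\le r^{-2}$. Their $t$-averages $\bar U_i(y)$ are subanalytic, because lengths of subanalytic subsets of a line are.

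Take as model the sum of two forms:

- the form of Step 1 with $V=r^{-2}+\sum V_\alpha$, with state $u_0$;
- $|I|$ times the form (6.1) on $\omega$ with weights $V_\alpha$ and $\bar U_i$, with state $\bar u$.

The model is good. Map $(u_0,\bar u)$ to $u=u_0|_{I\times\omega}+\bar u$. This induces a tame $\Pi$, since
$$\sqrt{U_i}\,(u-\eta_i)=\sqrt{U_i}\,u_0+\sqrt{U_i/\bar U_i}\cdot\sqrt{\bar U_i}\,(\bar u-\eta_i).$$

Conversely, given $u$, let $\bar u$ be its $t$-average. Let $u_0$ be $u-\bar u$, extended by reflection and cut off at scale $r$. The bound $r^{-2}\|u-\bar u\|^2\lesssim\|\partial_tu\|^2$ shows that the model energy is $\lesssim E_{j,r}$. Lemma 4.2 proves the claim.

**Step 3: the broken form.** Put $R=\lambda\sup_\Omega\rho$ and $m_i(r)=|D_i\cap\Sigma_r|\in\mathcal M$. Consider states consisting of rails $v_i$ and an independent function $u_{j,r}$ on each chart. Give them terminals $\xi$ and energy
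$$\int_0^R\Big(\sum_im_i(r)v_i'(r)^2+\sum_jE_{j,r}(u_{j,r};\xi,v(r))\Big)\frac{dr}r .\tag{6.2}$$
We show that this form is good.

For fixed $r$, the sum over $j$ is a good Markov form. Denote its data by $W_r^0$, $w_r$, $Q_r$, and its coefficients in (4.1) by $c_{ik}(r)$. A state of this sum has image $w_r[\xi,v(r)]+z_r$, an orthogonal sum with $z_r\in W_r^0$.

Take as model the direct integral of the spaces $W_r^0$, together with the ladder with $a_i=m_i/r$ and $b_{ik}=c_{ik}/r$. Testing with $u=0$ gives the integrability required of the rungs. The model is good by Proposition 5.2. By (4.1) its energy is comparable to (6.2).

It remains to obtain $w_r[\xi,v]$ tamely from the rung components. Choose definably a maximum spanning tree for the weights $c_{ik}(r)$. Deleting a tree edge $e=(i,k)$ leaves a component $S_e\ni i$. Maximality gives $Q_r(1_{S_e})\lesssim c_e$. By linearity,
$$w_r[\xi,v]=\sum_{e=(i,k)}\sqrt{c_e}\,(v_i-v_k)\,\frac{w_r[1_{S_e}]}{\sqrt{c_e}} .$$
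The last factors are tame vectors, so Lemma 4.2 applies.

**Step 4: reassembly.** Fix a piecewise linear bump $\beta\ge0$ supported in $(\lambda^{-1/2},\lambda^{1/2})$, with $\int\beta(s)\,ds/s=1$. Put $\varphi_{j,r}=\beta(r/\rho)\chi_{j,r}$. Then $\int_0^R\sum_j\varphi_{j,r}\,dr/r=1$ on $\Omega\setminus P$. Map a state of (6.2) to
$$u=\int_0^R\sum_j\varphi_{j,r}u_{j,r}\,\frac{dr}r .$$
Then $\sqrt{V_\alpha}(u-\xi_\alpha)$ is the same average of the functions $\sqrt{V_\alpha}(u_{j,r}-\xi_\alpha)$. On $D_i$, an integration by parts in $r$ gives
$$\nabla u=\int_0^R\Big(\sum_j\varphi_{j,r}\nabla u_{j,r}+\sum_j\big(u_{j,r}-v_i(r)\big)\nabla\varphi_{j,r}+\frac r\rho\,\beta\Big(\frac r\rho\Big)v_i'(r)\nabla\rho\Big)\frac{dr}r .$$

At a point $x$, only those $r$ with $x\in\Sigma_r$ contribute, and they have bounded $dr/r$-measure. By Cauchy–Schwarz, each term has squared $L^2$ norm bounded by a constant times (6.2), even with absolute values inside the integral. All kernels are definable, so these formulas define a tame $\Pi$.

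The function $u$ lies in $H^1_{\rm loc}(\Omega\setminus P)$ and has finite energy. Points are removable for $n\ge2$, so $u$ is a state of (6.1).

Conversely, bounded states of (6.1) are dense by truncation. Given one, take $u_{j,r}=u|_{Z_{j,r}}$ and the $v_i$ of Proposition 3.2(b). This is a preimage, and (3.1) bounds its energy. Lemma 4.2 completes the induction. ∎

*Proof of Theorem 2.* Apply Proposition 6.1 with extra parameters $\mu>0$ and $0<\eta<\operatorname{dist}(A,B)/3$, and with
$$V_1=\mu1_{\operatorname{dist}(\cdot,A)<\eta},\qquad V_2=\mu1_{\operatorname{dist}(\cdot,B)<\eta}.$$
Then $Q_{\mu,\eta}(0,1)\in\mathcal M$. By condition 2 of tameness, it lies within factors $1\pm\delta$ of a definable function, uniformly in $(\tau,\mu,\eta)$.

Minimizers may be taken between $0$ and $1$, so weak compactness in $H^1(\Omega)$ gives
$$C=\inf_\eta\sup_\mu Q_{\mu,\eta}(0,1).$$
Suprema and infima preserve definability and the class $\mathcal M$. This proves (a) and (b).

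For (c), every positive subanalytic germ is asymptotic to $c\,\varepsilon^q$ with $q\in\mathbb Q$. The operations defining $\mathcal E$ preserve log-monomials up to $\asymp$. So, unless $C$ is eventually zero, $C\asymp\mathfrak m$ for a log-monomial $\mathfrak m$.

Take $g$ from (b). The definable function $g/\mathfrak m$ is bounded above and below, so by o-minimality it has a finite positive limit. Hence
$$\limsup C/\mathfrak m\le\frac{1+\delta}{1-\delta}\,\liminf C/\mathfrak m .$$
Let $\delta\to0$. ∎

## 7. Escape times

*Proof of Theorem 1.* Fix a closed ball $B\subset\Omega_0$ and put $C=C(\Omega_\varepsilon;A_\varepsilon,B)\lesssim1$. We have $C=0$ exactly when $1\in H^1_A$, and then $T\equiv\infty$. So assume $C>0$.

Let $0\le h\le1$ be the equilibrium potential. Near $B$ it satisfies $-\Delta h=\nu$, where $\nu$ is a positive measure on $B$ of mass $C$. Taking $\varphi=h$ in (1.1) gives
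$$\int T^\mu\,d\nu+\int\mu T^\mu h=\int h .$$
We have $0\le\mu T^\mu\le1$ and $\int|\nabla(\mu T^\mu)|^2\le\mu|\Omega_\varepsilon|$. So every weak limit of $\mu T^\mu$ is a constant in $H^1_A$, and hence is zero. Therefore
$$\int T\,d\nu=\int_{\Omega_\varepsilon}h\asymp1.\tag{7.1}$$

Since $T^\mu\ge0$ and $|\Delta T^\mu|\le1$, Harnack's inequality gives $1+T\asymp1/C$ on compact subsets of $\Omega_0$. The hypothesis on $T_\varepsilon$ is thus equivalent to $0<C\to0$.

Now $\int|\nabla h|^2=C\to0$, so $h\to1$ in $L^2_{\rm loc}(\Omega_0)$. Since $|\Omega_\varepsilon|\to|\Omega_0|$, it follows that $\int h\to|\Omega_0|$. Taking $\varphi=CT^\mu/(1+CT^\mu)$ in (1.1) and letting $\mu\downarrow0$ gives
$$\int|\nabla\log(1+CT)|^2\le C|\Omega_\varepsilon|\to0 .$$
By interior estimates, every sequence $\varepsilon\to0$ has a subsequence along which $CT$ converges locally uniformly to a constant. By (7.1) that constant is $|\Omega_0|$. So $T_\varepsilon\sim|\Omega_0|/C$, and Theorem 2(c) finishes the proof. ∎

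Below, $L=\log(1/\varepsilon)$.

*Proof of Corollary 3.* Put $\mathcal V(\varepsilon)=|\Omega\cap B(p,\varepsilon)|$. By Lemmas 2.1 and 2.2 and the argument for Theorem 2(c), it is asymptotic to a multiple of a log-monomial. So it suffices to show that $C\asymp\varepsilon/L$ at a spike and $C\asymp\mathcal V/\varepsilon^2$ otherwise.

*Upper bounds.* A radial cutoff gives $C\lesssim\mathcal V/\varepsilon^2$. At a spike, the Łojasiewicz inequality puts $A_\varepsilon$ within distance $\varepsilon^{1+\eta}$ of finitely many segments of length $\varepsilon$, for some $\eta>0$. A logarithmic cutoff around them gives $C\lesssim\varepsilon/L$.

*Lower bounds.* Let $0\le u\le1$ be admissible for $C$. We first show
$$\int_\Omega\frac{(1-u)^2}{|x-p|^2}\lesssim E(u).\tag{7.2}$$
Proposition 3.2(a) and connectedness give $\int(1-u)^2\lesssim E(u)$. Apply (3.2) with $p\in P$. By Lemma 2.1, the area of $D_i\cap\partial B(p,t)$ is, for small $t$, either zero or comparable to a log-monomial. It is also $O(t^2)$. The one-dimensional Hardy inequality holds for such a weight, and applying it to $1-v_i$ gives (7.2).

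Let $K_\varepsilon=\overline B(p,\varepsilon/2)\setminus\Omega$, and extend $u$ by zero to $B(p,\varepsilon)$. Maz'ya's inequality [18, Ch. 14] gives
$$\operatorname{cap}(K_\varepsilon)\int_{B(p,\varepsilon)}u^2\lesssim\varepsilon^3E(u),$$
where $\operatorname{cap}(K_\varepsilon)\lesssim\varepsilon$ is the Newtonian capacity. With (7.2) this yields $C\gtrsim\mathcal V\operatorname{cap}(K_\varepsilon)/\varepsilon^3$.

Orthogonal projection does not increase capacity. If $p$ is not a spike, some planar projection of $(K_\varepsilon-p)/\varepsilon$ converges in Hausdorff distance to a set with interior. The boundaries of these projections have bounded length and boundedly many components, so their areas are bounded below. Thus $\operatorname{cap}(K_\varepsilon)\gtrsim\varepsilon$.

At a spike, $\mathcal V\asymp\varepsilon^3$. Project along a generic line not meeting the tangent cone away from its vertex. The image is a two-dimensional subanalytic germ, so it contains the region between two Puiseux arcs. The projection of $K_\varepsilon$ therefore contains a curved strip of length $\asymp\varepsilon$ and width at least a fixed power of $\varepsilon$. Thus $\operatorname{cap}(K_\varepsilon)\gtrsim\varepsilon/L$. ∎

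*Proof of Proposition 4.* Use coordinates $(t,y)\in\mathbb R\times\mathbb R^2$ and fix a rational $s\in[0,\frac12]$. Attach to $\Omega_0=(-1,0)\times(-1,1)^2$ the reflecting horn
$$\{0\le t<1,\ |y|<R(t)\},\qquad R(t)=\varepsilon(1+t/\varepsilon)^s.$$
Remove the absorbing wire $A_\varepsilon=\{0\le t\le1,\ |y|\le\varepsilon^2\}$. Put
$$\kappa=\inf_{w(0)=1}\int_0^1\Big(R^2w'^2+\frac{w^2}L\Big)dt .$$

For admissible $u$, extended by zero to the wire, let $w(t)$ be its mean on the cross-section. Then $R^2w'^2+w^2/L$ is bounded by a constant times the integral of $|\nabla u|^2$ over that cross-section. This uses $|R'|\le1$ and $\log(R/\varepsilon^2)\asymp L$. The trace inequality in $\Omega_0$ gives $\varepsilon(1-w(0))^2\lesssim E(u)$. Hence $C\gtrsim\min(\varepsilon,\kappa)$.

Conversely, multiply $w(\max(t,0))$ by a logarithmic cutoff that rises from $0$ to $1$ between distances $\varepsilon^2$ and $\varepsilon$ from the wire. This gives $C\lesssim\kappa+\varepsilon/L$.

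Finally, apply the formulas of Lemma 5.1 with a ramp of length $\varepsilon X$. For $s<\frac12$,
$$\kappa\asymp\varepsilon\inf_{X\ge2}\Big(X^{2s-1}+\frac XL\Big)\asymp\varepsilon L^{-k},\qquad k=\frac{1-2s}{2-2s}.$$
For $s=\frac12$,
$$\kappa\asymp\varepsilon\inf_{X\ge2}\Big(\frac1{\log X}+\frac XL\Big)\asymp\frac\varepsilon{\log L}.$$
In both cases $C\asymp\kappa$. The exponent $k$ takes every rational value in $(0,\frac12]$, and Theorem 1 turns these orders into asymptotic equivalences. ∎
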